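# Testing Identities among Products of Bounded-Read Determinants Using Local Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deterministic identity tests for sums of products usually require simple factors, such as linear or quadratic forms. Tests for symbolic determinants handle much richer polynomials, but only one or two at a time. In this work, we give a deterministic polynomial-time identity test for sums of a fixed number of products of bounded-read determinants. Each product may have arbitrarily many factors, each variable may occur in all of them, and the field is arbitrary. More generally, the test applies to any circuit of polynomial degree whose inputs are such products and have bounded transcendence degree. The algorithm is a local search on the entries of inverse matrices. We prove by a dimension count that its local optima behave generically for every bounded collection of factors, and we use valuations to pass to products of unbounded length.

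**Keywords:** polynomial identity testing; symbolic determinants; algebraic independence; local search; derandomization.

## 1 Introduction

Many algorithmic questions reduce to deciding whether a succinctly described polynomial is zero. For example, a bipartite graph has a perfect matching exactly when its symbolic adjacency matrix has nonzero determinant (Edmonds, 1967). Random substitution answers such questions efficiently, but a general deterministic test would imply new circuit lower bounds (Kabanets and Impagliazzo, 2004). It is therefore natural to ask which combinations of determinants, products and sums can be tested without randomness.

Several approaches have been developed. One line of work treats a single determinant whose coefficient matrices have rank one (Lovász, 1989; Geelen, 1999; Ivanyos et al., 2015). Chatterjee et al. (2025) extended this to a sum of two such determinants by characterizing matrices with equal principal minors. A second line limits how often a variable occurs in the entire computation, as in sums of read-once formulas (Shpilka and Volkovich, 2015) and multilinear bounded-read formulas (Anderson et al., 2015). A third allows a fixed number of arbitrarily long products, with factors that are linear (Kayal and Saxena, 2007), quadratic (Peleg and Shpilka, 2021, for three products), or sums of univariate polynomials (Dutta et al., 2021). The closest result in form is that of Agrawal et al. (2016). Building on Beecken et al. (2013), they test circuits whose inputs are products of linear forms and have bounded transcendence degree, in zero or large characteristic. Their argument uses the linearity of the factors, whereas a determinant can be irreducible, of high degree, and have exponentially many monomials.

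We solve the white-box problem for a fixed number of products of determinants whose coefficient matrices have any fixed rank. We also obtain the extension to bounded transcendence degree, in every characteristic. Two difficulties arise. First, a nonzero relation among a few determinants may become visible only after very many coordinates change. Second, the products involve unboundedly many determinants in the same variables. Our method uses three earlier ideas: improving a substitution a few coordinates at a time (Geelen, 1999; Bläser et al., 2018), shifting to a well-chosen point and then freeing a few variables (Shpilka and Volkovich, 2015), and preserving identities by preserving transcendence degree (Beecken et al., 2013).

## 2 Method

### 2.1 Notation

Let $\mathbb F$ be a field, $x=(x_1,\ldots,x_n)$ a vector of indeterminates, and $[n]=\{1,\ldots,n\}$. For $Z\subseteq[n]$, let $x_Z$ be $x$ with the coordinates outside $Z$ replaced by zero. Thus $\xi+x_Z$ is the generic point of the coordinate subspace through $\xi$ in which only $Z$ is free.

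Running time counts field operations. We assume that polynomially many distinct field elements are available. A small finite field is first replaced by an extension of polynomial size, which affects neither identities nor transcendence degrees.

### 2.2 Bounded-Read Determinants

An *$r$-pencil* is a square matrix
$$M(x)=M_0+\sum_{a=1}^n x_aM_a,\qquad \operatorname{rank}M_a\le r\quad(a\in[n]).$$
Neither its order nor $M_0$ is restricted. We call $\det M(x)$ an *$r$-determinant*. This includes read-$r$ determinants, in which each variable occurs in at most $r$ entries. Our main objects are the polynomials
$$F=\sum_{i=1}^k c_i\prod_{j=1}^{m_i}f_{ij},\tag{1}$$
where $c_i\in\mathbb F$ and each $f_{ij}$ is given by an $r$-pencil. Only $r$ and $k$ are fixed.

### 2.3 The Kernel and Its Update Rule

A *$w$-system* is a list of $w$ many $w$-pencils $M^1,\ldots,M^w$, with repetitions allowed. Put $f_i=\det M^i$, and call a point *regular* if no $f_i$ vanishes there. Factor $M^i_a=U^i_aV^i_a$, where $U^i_a$ has $w$ columns. The indices $a\in[n]$ are called *sites*. We also allow auxiliary sites, which carry constant matrices $U^i_a,V^i_a$ of the same shapes but no variable.

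The *kernel* consists of the blocks
$$K^i_{ab}(x)=V^i_aM^i(x)^{-1}U^i_b .$$
For a list $B$ of sites, let $\Delta_B(x)$ be the tuple containing all $f_i(x)$ and all entries of $K^i_{ab}(x)$ with $a,b\in B$.

Suppose that $x'$ is regular and $y$ is supported on $Z$, and put $Y=\bigoplus_{a\in Z}y_aI_w$. With kernels on the right evaluated at $x'$, the determinant lemma and the Woodbury identity give
$$
\begin{aligned}
f_i(x'+y)&=f_i(x')\det(I+K^i_{ZZ}Y),\\
K^i_{BB}(x'+y)&=K^i_{BB}-K^i_{BZ}Y(I+K^i_{ZZ}Y)^{-1}K^i_{ZB}.
\end{aligned}\tag{2}
$$
Hence the dependence on any set of variables is described by a bounded amount of data per pair of sites, whatever the values of the other variables.

### 2.4 Local Search

**Definition 1** (Test). A *test of order $s$* is a rational function $\psi(x)=P(\Delta_B(x))$. Here $B$ is a list of $s$ sites, with repetitions allowed, and $P$ is an integer polynomial of degree at most $s$ with coefficients in $[-s,s]$.

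A test of order $s$ is also a test of order $s+1$. For fixed $w$ and $s$, there are polynomially many tests. By (2), the *cleared test*
$$\psi(x'+y)\prod_i\det(I+K^i_{ZZ}Y)^s\tag{3}$$
is a polynomial in $y$. Its coefficients are integer polynomials in $\Delta_{(B,Z)}(x')$, drawn from a finite list that depends only on $w$, $s$ and $|Z|$.

**Definition 2** (Stable point). A regular point $\xi$ is *$t$-stable* if every test of order $t$ that vanishes at $\xi$ also vanishes at $\xi+x_Z$ whenever $|Z|\le t$.

> **Algorithm 1: Local search.**
> *Input:* a family of $w$-systems, a point $\xi$ regular for all of them, and a finite set $\Omega\subset\mathbb F$.
> 1. Enumerate all ways to replace at most $t$ coordinates of $\xi$ by elements of $\Omega$.
> 2. If a replacement is regular for all systems and increases the total number of nonvanishing tests of order $t$, accept it and return to Step 1.
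> 3. Otherwise output $\xi$.

**Lemma 1.** *Fix $w$ and $t$. For a sufficiently large $\Omega$ of polynomial size, Algorithm 1 runs in polynomial time and returns a point that is $t$-stable for every system in the family.*

## 3 Theoretical results

The first theorem shows that a stable point satisfies no accidental relation of small order.

**Theorem 1.** *For all $w$ and $s_0$ there is an integer $t$ with the following property. For every field, every $w$-system and every $t$-stable point $\xi$, a test of order $s_0$ that vanishes at $\xi$ vanishes identically.*

All proofs are given in the supplement. For Theorem 1, we take a minimal set of variables needed to expose a relation, and use Ramsey's theorem to make the kernel homogeneous on part of this set. Minimality then forces a loss of one dimension whenever a site is added. This loss is incompatible with the growth of dimension in a homogeneous array.

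Theorem 1 concerns a bounded number of determinants. Our main result allows arbitrarily many.

**Theorem 2.** *Fix $r$ and $k$. Given $r$-pencils with determinants $f_1,\ldots,f_m$, a deterministic polynomial-time algorithm identifies the zero determinants and computes a point $\xi$ with the following property.*

*Let $T_1,\ldots,T_p$ be any products of nonnegative powers of the nonzero $f_j$, with transcendence degree $\tau\le k$ over $\mathbb F$. Then there is a set $Z\subseteq[n]$ of size $\tau$ such that, for every polynomial $\Phi$ over $\mathbb F$,*
$$\Phi(T_1,\ldots,T_p)=0\iff\Phi\big(T_1(\xi+x_Z),\ldots,T_p(\xi+x_Z)\big)=0.\tag{4}$$

*Consequently, given the products, a circuit for $\Phi$ and a degree bound $\Lambda$ for $\Phi(T_1,\ldots,T_p)$, this polynomial can be tested for zero in deterministic time polynomial in the input size and $\Lambda$. In particular, identity testing for (1) is in deterministic polynomial time. Over $\mathbb Q$ and finite fields, the test for (1) has polynomial bit complexity.*

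Compared with Agrawal et al. (2016), Theorem 2 replaces linear factors by $r$-determinants and places no condition on the characteristic. Their test is black-box, whereas ours reads the pencils. In place of the Jacobian, our proof detects algebraic independence by valuations, in the spirit of Bieri and Groves (1984). It uses the fact that a valuation has only boundedly many extensions to a field extension of bounded degree.

## 4 Examples

**Branching programs.** Consider an algebraic branching program in which each variable occurs on at most $r$ edges. Its width is arbitrary, and different paths may read the variables in different orders. The standard conversion to a determinant uses each edge label once, so the program computes an $r$-determinant. Theorem 2 therefore tests sums of $k$ products of such programs, and hence of read-$r$ formulas. No multilinearity is needed.

**Mixed factors.** Every quadratic polynomial is, up to sign, a 2-determinant, because
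$$\det\begin{pmatrix}I&Qx+b\\x^T&-c\end{pmatrix}=-(x^TQx+b^Tx+c).$$
Determinants of Tutte matrices are also 2-determinants. All these kinds of factors can occur together in one instance.

**Determinantal processes.** A determinantal point process with a possibly nonsymmetric kernel $L$ has generating function $\det(I+\operatorname{diag}(x)L)/\det(I+L)$, a constant multiple of a 1-determinant. If the edges of a hypergraph are drawn independently from such processes, each with its own kernel, the generating function of the degree vector is a product of these polynomials. Theorem 2 decides whether two mixtures of a fixed number of such models, with rational parameters, have the same joint degree distribution.

## 5 Conclusion

We have derandomized identity testing for a fixed number of products of bounded-read determinants, and more generally for circuits of bounded transcendence degree over such products. The constant in Theorem 1 comes from a compactness argument, so we obtain no explicit exponent in terms of $r$ and $k$. It would be useful to find a reasonable exponent, and to decide whether this class has explicit hitting sets of polynomial size.

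## Supplement

### S1 Proof of Lemma 1

Let $Q$ be the total number of tests of order $t$. Let $c=c(w,t)$ bound the degree of their cleared forms (3) when $|Z|\le t$, and take $|\Omega|>cQ$. At most $Q$ replacements are accepted, and each search takes polynomial time.

Suppose that some test vanishes at the current point $\xi$ but not at $\xi+x_Z$, where $|Z|\le t$. Multiply its cleared form by those of all tests that are nonzero at $\xi$, which include the determinants. The product is a nonzero polynomial of degree at most $cQ$. It is therefore nonzero at some $y$ with $\xi_a+y_a\in\Omega$ for all $a\in Z$. This gives an acceptable replacement, so the algorithm does not stop at $\xi$. ∎

### S2 Homogeneous arrays

For finite tuples $X,X'$ in a field, let $d(X)$ be the transcendence degree of $X$ over the prime field, and put $d(X\mid X')=d(X,X')-d(X')$. Conditional dimensions obey the chain rule and do not increase when the conditioning tuple is enlarged.

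Write $X\to X'$ if every integer polynomial vanishing at $X$ vanishes at $X'$. This is an inclusion of prime ideals over the prime field. It implies $d(X')\le d(X)$, with strict inequality if the ideals differ.

An array $(\zeta_{ab})_{a<b}$ of tuples of length $\ell$, indexed by positive integers, is *homogeneous* if the ideal of $\zeta_A=(\zeta_{ab})_{a<b\text{ in }A}$ depends only on $|A|$. Write $R<C$ if every element of $R$ is smaller than every element of $C$. In that case, $R\times C$ also denotes the corresponding tuple of entries.

**Lemma 2.** *For a homogeneous array, there are integers $\delta\ge0$ and $q\ge1$ such that:*

1. *$d(\zeta_A)\ge\delta\binom{|A|}{2}$ for every finite $A$.*
2. *If $R<C$ and $|R|=|C|=q+1$, then each entry of $R\times C$ has dimension at most $\delta$ conditional on the other entries of $R\times C$.*

*Proof.* Let $\delta$ be the minimum, over finite $A$ and $a<b$ in $A$, of the dimension of $\zeta_{ab}$ given the other entries of $\zeta_A$. The chain rule gives the first assertion.

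By homogeneity, $g(p,c)=d(R\times C)$ depends only on $p=|R|$ and $c=|C|$. Take a configuration attaining $\delta$, and let $W$ consist of its indices other than $a,b$. After spreading out the indices, replace $a$ by a block $R$ and $b$ by a block $C$. Given the entries within $W$ and those between $W$ and $R\cup C$, each entry of $R\times C$ has dimension at most $\delta$. Hence
$$g(p,c)\le\delta pc+\ell|W|(p+c)+\ell|W|^2.\tag{5}$$

For fixed $p$, the increments $g(p,c+1)-g(p,c)$ are nonincreasing nonnegative integers. Let $\lambda_p$ be their eventual value. We have $\lambda_0=0$, and (5) gives $\lambda_p\le\delta p+\ell|W|$. Thus $\lambda_{p+1}-\lambda_p\le\delta$ for some $p$. Fix this $p$, and choose $c$ with $g(p+1,c+1)-g(p+1,c)=\lambda_{p+1}$.

Let $|R|=p+1$ and $|C|=c+1$. For any $a\in R$ and $b\in C$, put $R^-=R\setminus\{a\}$, $C^-=C\setminus\{b\}$, and
$$\mu=d(R^-\times\{b\}\mid R\times C^-).$$
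Spread out the indices and insert $N$ columns in the position of $b$. This gives $g(p,N)\le g(p+1,c)+N\mu$ for every $N$, so $\mu\ge\lambda_p$. By the chain rule, the dimension of $\zeta_{ab}$ given the rest of $R\times C$ is $\lambda_{p+1}-\mu\le\delta$. Further rows and columns only add conditioning, so $q=\max(p,c,1)$ works. ∎

### S3 Proof of Theorem 1

Suppose that the theorem fails for $w,s_0$. For each $t\ge s_0$, choose a counterexample over a field $\mathbb F_t$, and translate its stable point to $0$.

**Step 1: minimal sets of variables.** Call $\Gamma\subseteq[n]$ *$s$-active* if some test of order $s$ vanishes at $0$ but not at $x_\Gamma$. The set $[n]$ is $s_0$-active, and an $s$-active set is $(s+1)$-active. We can therefore choose
$$\Gamma_{s_0}\supseteq\Gamma_{s_0+1}\supseteq\cdots\supseteq\Gamma_t,$$
where $\Gamma_s$ is an inclusion-minimal $s$-active set. Let $\psi_s$ be a test witnessing this, with list of sites $B_s$. Stability gives $|\Gamma_t|>t$.

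For $A\subseteq Z\subseteq\Gamma_t$, with $A$ listed increasingly, define
$$D_s(A,Z)=\Delta_{(B_s,A)}(x_{\Gamma_s\setminus Z}).$$
These tuples have three properties.

**(a)** If $Z\subseteq Z'$, then $D_s(A,Z)\to D_s(A,Z')\to\Delta_{(B_s,A)}(0)$. Indeed, all entries are regular at $0$, and each arrow sets variables to zero.

**(b)** If $Z\ne\varnothing$, every test of order $s$ vanishing at $0$ vanishes at $x_{\Gamma_s\setminus Z}$. This is the minimality of $\Gamma_s$.

**(c)** If $a\in\Gamma_t\setminus A$, some integer polynomial vanishes at $D_s(A,A\cup\{a\})$ but not at $D_s(A,A)$. It belongs to a finite list depending only on $w$, $s$ and $|A|$.

To verify (c), apply (3) to $\psi_s$ with $y=x_A$. For $x'=x_{\Gamma_s\setminus A}$, some coefficient is nonzero because $\psi_s(x_{\Gamma_s})\ne0$. For $x'=x_{\Gamma_s\setminus(A\cup\{a\})}$, every coefficient vanishes by (b).

**Step 2: a homogeneous limit.** For $h\le t$, color each $Z\subseteq\Gamma_t$ of size at most $h$ as follows. For every $s_0\le s\le h$ and every $A\subseteq Z$, identified by its positions in $Z$, record which integer polynomials with degree and coefficients bounded by $h$ vanish at $D_s(A,Z)$, and which vanish at $\Delta_A(0)$.

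The number of colors is bounded in terms of $h$ and $w$. Since $|\Gamma_t|\to\infty$, Ramsey's theorem gives integers $h_t\to\infty$ and sets $S_t\subseteq\Gamma_t$ of size $h_t$ in which subsets of equal size have equal color, for $h=h_t$. Label $S_t$ increasingly by $1,\ldots,h_t$.

Take a nonprincipal ultraproduct of the fields $\mathbb F_t(x)$. For every $s\ge s_0$ and all finite sets $A\subseteq Z$ of positive integers, we obtain tuples $D_s(A,Z)$ and $\Delta_A(0)$ in this field. An integer polynomial vanishes on such a tuple exactly when it does so for almost all $t$.

Properties (a) and (b) persist. So does (c), because its list is finite. For each $s$, the ideal of $D_s(A,Z)$ now depends only on the order pattern of $(A,Z)$, and the ideal of $\Delta_A(0)$ depends only on $|A|$.

**Step 3: choosing $s$.** Apply Lemma 2 to the array
$$\zeta_{ab}=\big(K^i_{ab}(0),K^i_{ba}(0)\big)_{i\le w}$$
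to obtain $\delta$ and $q$. For $|A|=2q+2$, the ideal of $\Delta_A(0)$ is finitely generated. Fix $s\ge\max(s_0,2q+2)$ so that it has integer generators with degrees and coefficients bounded by $s$. We write $D=D_s$ from now on.

By (a) and (b), for every $Z\supseteq A$, the subtuple $\Delta_A$ of $D(A,Z)$ has exactly the same ideal as $\Delta_A(0)$. Hence the second assertion of Lemma 2 also holds for the kernel entries in $D(Z,Z)$, for every rectangle with indices in $Z$.

**Step 4: counting dimensions.** Let $|A|=m$. The number $d(D(A,Z))$ depends only on how many elements of $Z\setminus A$ lie in each of the $m+1$ gaps determined by $A$. By (a), it is nonincreasing in each of these counts.

Let $e(m)$ be its value when all gaps are empty, and let $u(m)$ be its minimum. The minimum is attained whenever all gaps are sufficiently large. Property (a) and Lemma 2 give
$$\delta\binom m2\le u(m)\le e(m).\tag{6}$$
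Put $\varphi(j)=u(j+1)-u(j)-\delta j$. We claim that, for each $j\ge2q$ and all sufficiently large $m$,
$$e(m+1)\le e(m)+\delta m+\varphi(j)-1.\tag{7}$$

Take $Z=[m+1]$. Choose $W\subset Z$ of size $j$ and $a\in Z\setminus W$, with at least $q$ elements of $W$ on each side of $a$. For large $m$, these indices can be spaced so that
$$d(D(W,Z))=u(j),\qquad d(D(W\cup\{a\},Z))=u(j+1).$$
Put $A=Z\setminus\{a\}$, and reveal $D(Z,Z)$ in three stages.

First reveal $D(A,Z)$. By (a) and (c), its ideal strictly contains that of $D(A,A)$, so its dimension is at most $e(m)-1$.

Next reveal $D(W\cup\{a\},Z)$. Since $D(W,Z)$ is already known, this adds at most $u(j+1)-u(j)=\delta j+\varphi(j)$.

Finally reveal the kernel entries between $a$ and each of the $m-j$ sites $b\in A\setminus W$. Choose $q$-element subsets $W_-,W_+\subseteq W$ to the left and right of $a$. Use the rectangle
$$
\begin{cases}
(W_-\cup\{a\})\times(W_+\cup\{b\}),&b>a,\\
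(W_-\cup\{b\})\times(W_+\cup\{a\}),&b<a.
\end{cases}
$$
All its entries except the one for $\{a,b\}$ are known. By Step 3, each $b$ adds at most $\delta$. Summing the three contributions proves (7).

It follows that, for each fixed $j\ge2q$,
$$e(m)\le\delta\binom m2+(\varphi(j)-1)m+O(1).\tag{8}$$
Together with (6), this shows that $\varphi(j)\ge1$ for all $j\ge2q$. We can therefore choose $j\ge2q$ minimizing the integer $\varphi(j)$. For this choice,
$$u(m)=u(0)+\sum_{i<m}\big(\delta i+\varphi(i)\big)\ge\delta\binom m2+\varphi(j)m-O(1).$$
This contradicts (8) and $u(m)\le e(m)$. ∎

### S4 Products of unbounded length

We use the following standard facts, valid over every field.

* **Perron's bound.** Algebraically dependent polynomials of degree at most $\gamma\ge1$ in $\tau$ variables satisfy a nonzero relation of degree at most $\gamma^\tau$ (see Beecken et al., 2013).
* **Bézout's bound.** If $\tau$ such polynomials are algebraically independent, the rational function field has degree at most $\gamma^\tau$ over the field they generate.
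* **Valuations.** A real valuation has at least one and at most $N$ extensions to a field extension of degree $N$. The valuations of the nonzero roots of a polynomial are the negatives of the slopes of its Newton polygon.

**Lemma 3.** *Let $\tau,\gamma\ge1$, and put $N=\gamma^\tau$, $H=N(N+1)$ and $E=H(\gamma H)^\tau$. Let $z=(z_1,\ldots,z_\tau)$, and let $g_1,\ldots,g_m\in\mathbb L[z]$ and $\bar g_1,\ldots,\bar g_m\in\mathbb F[z]$ be nonzero polynomials of degree at most $\gamma$ over fields $\mathbb L$ and $\mathbb F$.*

*Assume the following for every $I\subseteq[m]$ with $|I|\le\tau+N$. A family of monomials of degree at most $E$ in $(g_j)_{j\in I}$ is linearly dependent over $\mathbb L$ if and only if the corresponding family in $(\bar g_j)_{j\in I}$ is linearly dependent over $\mathbb F$.*

*If $\tau$ monomials in the $g_j$, of arbitrary degrees, are algebraically independent over $\mathbb L$, then the corresponding monomials in the $\bar g_j$ are algebraically independent over $\mathbb F$.*

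*Proof.* Call the monomials $T_i$ and $\bar T_i$. Give $T_1,\ldots,T_\tau$ rationally independent real weights. Extend the resulting monomial valuation, which is trivial on $\mathbb L$, to a valuation $v$ of $\mathbb L(z)$. It suffices to find a valuation $\bar v$ of $\mathbb F(z)$, trivial on $\mathbb F$, with
$$\bar v(\bar g_j)=v(g_j)\quad\text{for all }j.\tag{9}$$
Indeed, the $\bar T_i$ then have rationally independent values, so they are algebraically independent.

The $v(T_i)$ are integer combinations of the $v(g_j)$. Hence some set $J$ of $\tau$ indices has rationally independent values $v(g_j)$. The tuple $g_J$ is algebraically independent, and $v$ restricts to the monomial valuation on $\mathbb L(g_J)$ with these weights. By Perron's bound and the hypothesis, $\bar g_J$ is also algebraically independent. Give $\mathbb F(\bar g_J)$ the monomial valuation with the same weights. By Bézout's bound, it has at most $N$ extensions $\bar v_l$ to $\mathbb F(z)$.

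Suppose that every $\bar v_l$ violates (9). Choose one violating index for each, and let $I_0$ be the set of chosen indices. Then $|I_0|\le N$ and $I_0\cap J=\varnothing$. Each linear form
$$(\alpha_j)_{j\in I_0}\longmapsto\sum_{j\in I_0}\alpha_j\big(v(g_j)-\bar v_l(\bar g_j)\big)$$
is nonzero. Their product has degree at most $N$, so it is nonzero at some $\alpha\in[N+1]^{I_0}$. Put $h=\prod g_j^{\alpha_j}$ and $\bar h=\prod\bar g_j^{\alpha_j}$. These are monomials of degree at most $H$, and
$$\bar v_l(\bar h)\ne v(h)\quad\text{for every }l.\tag{10}$$

The relations among $(g_J,h)$ form a principal ideal generated by an irreducible polynomial $P$. Define $\bar P$ in the same way for $(\bar g_J,\bar h)$. By Perron's bound, both have degree at most $(\gamma H)^\tau$. The degree of $P$ is the least degree at which the monomials in $(g_J,h)$ become linearly dependent. Its support is the unique minimal dependent family of monomials up to that degree. The same description applies to $\bar P$, so the hypothesis with $I=J\cup I_0$ shows that $P$ and $\bar P$ have the same support.

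The monomial valuation of a polynomial depends only on its support. Thus the univariate polynomials $P(g_J,\cdot)$ and $\bar P(\bar g_J,\cdot)$ have the same Newton polygon. The first has the root $h$, so the second has a root of value $v(h)$ in a valued algebraic closure of $\mathbb F(\bar g_J)$.

By Gauss's lemma, $\bar P(\bar g_J,\cdot)$ is irreducible over $\mathbb F(\bar g_J)$. There is therefore an embedding of $\mathbb F(z)$ into this closure that fixes $\mathbb F(\bar g_J)$ and sends $\bar h$ to that root. Pulling back the valuation gives an extension $\bar v_l$ contradicting (10). ∎

### S5 Proof of Theorem 2

**Step 1: a common regular point.** We first decide whether a given $r$-pencil $M$ has nonzero determinant. Start at the origin. At the current point, choose a largest nonsingular submatrix $M[I,J]$. If it is all of $M$, stop. Otherwise form the $r$-pencil
$$\widehat M(x)=\begin{pmatrix}M(x)&E_1\\E_2^T&0\end{pmatrix},$$
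where $E_1$ and $E_2$ consist of the identity columns indexed outside $I$ and $J$, respectively. Its determinant is $\pm\det M(x)[I,J]$. The lower right block of its inverse is the negative of the Schur complement of $M(x)[I,J]$ in $M(x)$.

Regard $r$ copies of $\widehat M$ as an $r$-system. Add one auxiliary site for each standard basis vector, so that every entry of $\widehat M^{-1}$ is a test of order 2. Run Algorithm 1 with the value of $t$ from Theorem 1 for $w=r$ and $s_0=2$.

If the Schur complement vanishes at the resulting point, it vanishes identically, and $\det M=0$. Otherwise the rank of $M$ has increased, and we repeat. The number of repetitions is at most the order of $M$.

Discard the zero determinants. For each remaining $f_j$, we have found a point where it is nonzero. Interpolate a curve of degree less than $m$ through these points. The restriction of $\prod_j f_j$ to the curve is nonzero and has polynomial degree. Trying polynomially many parameter values gives a point where all the $f_j$ are nonzero.

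**Step 2: choosing $\xi$.** Put $\gamma=rk$ and $w=\max(r,k+\gamma^k)$. Consider all $w$-systems formed from the remaining pencils; there are at most $m^w$.

Let $z$ be supported on a set $Z$ of size $\tau\le k$. By (2), $f_j(x'+z)$ has degree at most $\gamma$ in $z$, and its coefficients are fixed integer polynomials in $\Delta_Z(x')$. Each linear dependence in the hypothesis of Lemma 3 is expressed by the vanishing of minors of a coefficient matrix. These minors involve at most $w$ pencils and come from a finite list depending only on $r$ and $k$. They are therefore tests of some order $s_0=s_0(r,k)$.

Take $t$ from Theorem 1 for this $w$ and $s_0$. By Lemma 1, we can compute in polynomial time a point $\xi$ that is $t$-stable for all these systems.

**Step 3: preservation of relations.** If $\tau=0$, the products are constant and (4) is immediate. Otherwise assume that $T_1,\ldots,T_\tau$ are algebraically independent. Extend them to a transcendence basis of $\mathbb F(x)$ by adjoining $n-\tau$ variables, and let $Z$ index the other $\tau$ variables. Then $T_1,\ldots,T_\tau$ are algebraically independent over $\mathbb L=\mathbb F(x_a:a\notin Z)$.

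Put $x'=\xi+x_{[n]\setminus Z}$, and define
$$g_j(z)=f_j(x'+z),\qquad\bar g_j(z)=f_j(\xi+z).$$
These polynomials are nonzero because $f_j(\xi)\ne0$. A test of order $s_0$ vanishing at $x'$ vanishes at $\xi$ by specialization, and Theorem 1 gives the converse. The hypothesis of Lemma 3 therefore holds. Hence $T_1(\xi+x_Z),\ldots,T_\tau(\xi+x_Z)$ are algebraically independent over $\mathbb F$.

Substitution gives a surjection
$$\mathbb F[T_1,\ldots,T_p]\longrightarrow\mathbb F[T_1(\xi+x_Z),\ldots,T_p(\xi+x_Z)]$$
between finitely generated domains of the same dimension $\tau$. A nonzero prime kernel would lower the dimension, so the map is an isomorphism. This proves (4).

**Step 4: the identity test.** For every $Z$ with $|Z|\le k$, evaluate $\Phi(T_1,\ldots,T_p)$ on a grid with $\Lambda+1$ values per coordinate in $Z$, keeping the other coordinates at $\xi$. By (4), the polynomial is zero exactly when all these evaluations vanish. There are at most $(n+1)^k(\Lambda+1)^k$ of them.

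For (1), first delete the products that contain a zero factor. At most $k$ products remain, so the condition on transcendence degree holds automatically. The sum of the orders of all listed pencils is a degree bound.

Over $\mathbb Q$, take every grid to consist of small integers. Algorithm 1 only overwrites coordinates by grid values, and interpolation is used once. All points therefore have polynomial bit length, and all evaluations use matrix inversions, determinants and products of polynomial size. This gives polynomial bit complexity over $\mathbb Q$; over finite fields it is immediate. ∎
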